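\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb, amsthm, enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Gb}{\mathbb{G}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Rb}{\mathbb{R}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Xc}{\mathcal{X}}
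\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\Cl}{\widehat{\mathrm{Cl}}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[Logarithmic Periods]{Logarithmic Periods and the Gross--Zagier Formula at Each Real Place}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We insert a logarithm into Hecke's torus integral of a Hilbert newform of parallel weight two and root number $-1$. When the form transfers to a Shimura curve, we prove that the result is a Mazur--Tate height of rational points, which is an element of the Arakelov class group. Thus the Gross--Zagier formula over a totally real field splits into one identity for each real place.
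\end{abstract}
\maketitle

\section{Introduction}
In \cite{GZ86}, Gross and Zagier prove that an elliptic curve $E/\Qb$ of analytic rank one has a rational point $P$ with
\begin{equation}\label{eq:GZ}
L'(E,1)/\Omega_E=\gamma\,\hat h(P),\qquad \gamma\in\Qb^\times .
\end{equation}
Zhang \cite{Zh01} and Yuan--Zhang--Zhang \cite{YZZ13} extended their formula to modular elliptic curves over a totally real field $F$ of degree $n$, provided that the associated automorphic representation $\pi$ satisfies
\begin{equation}\label{eq:JL}\tag{JL}
n \text{ is odd, or } \pi_{v_0}\text{ is a discrete series for some finite place } v_0 .
\end{equation}
One place of multiplicative reduction is enough for this. The height is a sum
$\hat h(P)=\sum_{j=1}^n\lambda_j(P)+\sum_{v\nmid\infty}\lambda_v(P)\log \Nm v$
of N\'eron functions. The $\lambda_v(P)$ are rational, and
$$
\lambda_j(P)=-\log\big|e^{-u\eta(u)/2}\sigma(u)\Delta^{1/12}\big|,
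$$
where $u$ is an elliptic logarithm of $P$ at the $j$-th real place.

Mazur and Tate \cite{MT83} observed that these terms need not be added up. Let $\Lambda\subset\Rb^n$ be the $\Qb$-span of the logarithmic unit lattice, so that $\Cl:=\Rb^n/\Lambda$ is the Arakelov class group of $F$ tensored with $\Qb$. Each finite place has a class $[v]\in\Cl$, and
$$
\mathbf h(P):=(\lambda_1(P),\dots,\lambda_n(P))+\sum_v\lambda_v(P)[v]\in\Cl
$$
is a quadratic form on $E(F)$. The sum of its coordinates is $\hat h(P)$. Formula \eqref{eq:GZ} says nothing about the other $n-1$ directions.

The left hand side of \eqref{eq:GZ} is also a sum. It is the integral of $\sum_j\log|y_j|$ against a harmonic form $\omega_E$ over Hecke's cycle $C$, which is a union of quotients of $\Rb_+^n$ by units. A single $\log|y_j|$ is multivalued on $C$. Weights of this kind appear in the theta integrals $\int_1^{\varepsilon}\theta(\tau,t)\log t\,\frac{dt}t$ of Charollois--Li \cite{CL20} and Li--Roehrig \cite{LR23}, where they produce logarithms of algebraic numbers. For an elliptic cusp form and a closed geodesic, Bertolini and Darmon \cite{BD04} defined a derived period, and conjectured on numerical evidence that it computes a Mazur--Tate pairing.

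In this paper, we correct the integrals $\int_C\log|y_j|\,\omega_E$ by a boundary term to obtain a \emph{logarithmic period} $\Lc(\omega_E)\in\Cl$ (see \eqref{eq:L}), and we evaluate it.

\begin{thm}\label{thm:intro}
Let $F$ be totally real of degree $n\ge2$, and let $E/F$ be a modular elliptic curve of root number $-1$ satisfying \eqref{eq:JL}. Let $\Omega_E$ be the period defined by \eqref{eq:Hecke}.
\begin{enumerate}[(i)]
\item If $L'(E,1)\neq0$ and $P\in E(F)$ has infinite order, then
$$
\Lc(\omega_E)=\gamma\,\mathbf h(P)\ \text{ in }\Cl,\qquad \gamma=\frac{L'(E,1)}{\Omega_E\,\hat h(P)}\in\Qb^\times .
$$
\item If $L'(E,1)=0$, then $\Lc(\omega_E)=0$.
\end{enumerate}
\end{thm}

In case (i), the $j$-th corrected integral is therefore $\gamma\lambda_j(P)$ plus a rational multiple of the logarithm of an element of $F$, whose factorization is read off from $P$. In case (ii), it is a rational multiple of the logarithm of a unit.

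\begin{rmk}
There is no condition on the conductor or the class number, and Theorem \ref{thm:main} allows arbitrary Hecke fields. The proof of (i) does not use \eqref{eq:GZ}, and it computes no intersection multiplicity. We do not relate $\gamma$ to the Tate--Shafarevich group.
\end{rmk}

\begin{rmk}
We compare two CM fields with a totally real and a split torus, following Gross--Kohnen--Zagier \cite{GKZ87} and the function field work of Howard--Shnidman \cite{HS19}. Linear independence of logarithms of primes is used to avoid bad places in \cite{BY09, AGHM18}. Lemma \ref{lem:v0} follows the treatment of superspecial places in \cite{YZZ13}, and Lemma \ref{lem:split} adapts Perrin-Riou's use of universal norms \cite{PR87}.
\end{rmk}

Section \ref{sec:pre} collects the results that we quote. Section \ref{sec:log} defines logarithmic periods and evaluates them on classes dual to real quadratic cycles. Section \ref{sec:orb} is local. The last section compares the outcome with heights of CM divisors and proves Theorem \ref{thm:main}, of which Theorem \ref{thm:intro} is a special case.

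\section{Preliminaries}\label{sec:pre}
Throughout, $F$ has real embeddings $\sigma_1,\dots,\sigma_n$ with $n\ge2$, ring of integers $\Oc$ and adele ring $\Ab$. We put $G=\mathrm{PGL}_2$, $a(y)=\mat y001$, $\mathbf n(x)=\mat1x01$, $w=\mat01{-1}0$ and $\Hb^\pm=\Cb\smallsetminus\Rb$. The groups $\Oc_v^\times$ have volume one, and $Q_{s-1}$ is the Legendre function of the second kind.

\subsection{Heights}
Let $\Log\alpha=(\log|\sigma_j\alpha|)_j$ and $\Lambda=\Qb\cdot\Log\Oc^\times$. If the $h$-th power of a prime $v$ is generated by $\alpha$, then $[v]:=\frac1h\Log\alpha\in\Cl$. By unique factorization of ideals, the $[v]$ are linearly independent over $\Qb$. We write $\Fc=\bigoplus_v\Qb[v]$ for their span. The sum of the coordinates is a map $\deg:\Cl\to\Rb$, and
$$
\ell:F^\times\backslash\Ab^\times\to\Cl,\qquad \ell(y)=(\log|y_j|)_j-\sum_v\ord_v(y)[v]
$$
satisfies $\deg\ell(y)=\log|y|$.

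For an abelian variety $A/F$, N\'eron's local symbols define a bilinear pairing $\langle\,,\rangle:A(F)\times A^\vee(F)\to\Cl$ for which dual homomorphisms are adjoint \cite{MT83}. On an elliptic curve, $\langle P,P\rangle=2\mathbf h(P)$. Suppose that $D,D'$ are disjoint $F$-rational divisors on a smooth projective curve, of degree zero on each geometric component. Then on the Jacobian
\begin{equation}\label{eq:MT}
\langle D,D'\rangle=\big((D,D')_j\big)_j+\sum_v(D,D')_v[v].
\end{equation}
The local terms are as follows \cite{Gr86, GZ86}. At a finite place, $(D,D')_v=-\mathcal D\cdot\overline{D'}$, where $\mathcal D$ is a $\Qb$-divisor on a regular model that extends $D$ and is orthogonal to the vertical curves. If the components over $\sigma_j$ are compact hyperbolic surfaces $\Gamma\backslash\Hb$, then $(D,D')_j$ is the limit as $s\to1^+$ of the kernel $-\sum_{\gamma\in\Gamma}Q_{s-1}(\cosh \mathrm{dist}(z,\gamma z'))$ evaluated on $D\times D'$.

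\subsection{Hilbert Modular Varieties}
For a neat level $U\subset G(\Ab_f)$, let
$$
Y_U=G(F)\backslash(\Hb^\pm)^n\times G(\Ab_f)/U .
$$
Forms that decrease rapidly together with their derivatives compute $H^*_c(Y_U,\Rb)$ \cite{Bo81}. Our chains are allowed to run vertically into the cusps, so their homology is dual to $H_c^*$. Hecke operators act on chains by $\int_{T\Sigma}\alpha=\int_\Sigma T\alpha$.

Fix a cuspidal representation $\pi$ of $G(\Ab)$ of parallel weight two and \emph{root number $-1$}, with Hecke field $k\subset\Rb$. Its conjugates $\pi^\tau$, for $\tau:k\to\Rb$, have the same root number. The \emph{$\pi$-part} of a Hecke module is the sum of the generalized eigenspaces of all the $\pi^\tau$. By \cite{Ha87}, the $\pi$-part of $H_c^*(Y_U)$ lies in degree $n$ and consists of harmonic cusp forms. In any non-cuspidal eigensystem occurring in $H^*_c(Y_U)$, the eigenvalue of $T_v$ is $\zeta\Nm v+\zeta'$ with roots of unity $\zeta,\zeta'$.

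A \emph{projector} is a rational polynomial $e$ in the operators $T_v$, at places where $U$ is maximal, that projects $H_c^*(Y_U,\Qb)$ onto its $\pi$-part and is divisible by $T_\pf-\Nm\pf-1$ for some $\pf$. Projectors exist, since the latter operator is invertible on the $\pi$-part.

Let $\Hc_\pi$ be the space of harmonic cusp forms in the $\pi$-part, of any level, that have rational periods and are invariant under each map $z_j\mapsto\bar z_j$. It is a $k$-vector space, and $\Hc_\pi\otimes_k\Cb\cong\pi_f$. Fix a new vector $\omega_\pi\in\Hc_\pi$, written $\omega_E$ for an elliptic curve. Hecke's zeta integral spans the $a(F_v^\times)$-invariant functionals on $\pi_v$, and it is non-zero on the new vector. So the coinvariants of $\Hc_\pi$ under $a(\Ab_f^\times)$ are given by a $k$-linear map
$$
\mu:\Hc_\pi\to k,\qquad\mu(\omega_\pi)=1 .
$$

\subsection{Toric Periods}
For a quadratic character $\eta_v$ of $F_v^\times$, put
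$$
\epsilon(\pi_v,\eta_v)=\epsilon(\pi_v,\tfrac12)\,\epsilon(\pi_v\otimes\eta_v,\tfrac12)\,\eta_v(-1).
$$
This is $1$ if $\eta_v$ is trivial or $\pi_v$ is unramified, and it is $-1$ for the sign character at a real place. Below, $Z=K^\times/F^\times\subset G$ is a maximal torus, local or global, and $\chi$ is a quadratic character of it.
\begin{enumerate}[(P1)]
\item $\mathrm{Hom}_{Z(F_v)}(\pi_v,\chi_v)$ has dimension at most one. It is non-zero if $K_v$ is split or $\pi_v$ is unramified. For trivial $\chi_v$, it is non-zero exactly when $\epsilon(\pi_v,\eta_{K_v})=1$ \cite{Wa85, Tu83, Sa93}. If $\pi_v$ is a discrete series, then $\epsilon(\pi_v,\eta_v)=-1$ for some $\eta_v$ \cite{Wa91}.
\item If $\pi_v$ and $\chi_v$ are unramified and $\Oc_{K_v}\subset M_2(\Oc_v)$, then a non-zero functional in (P1) is non-zero on the spherical vector \cite{GP91}.
\item If all the spaces in (P1) are non-zero and $L(\pi_K\otimes\chi,\frac12)\ne0$, then the $(Z,\chi)$-period is non-zero on $\pi$ \cite{Wa85}.
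\item If one quadratic twist of $\pi$ with prescribed components at finitely many places has root number $1$, then some such twist has non-zero central value \cite[Theorem B]{FH95}.
\end{enumerate}

\subsection{Shimura Curves}\label{sec:Sh}
Assume \eqref{eq:JL}. If $n$ is odd, everything that concerns $v_0$ is to be omitted. Let $\Bb$ be the quaternion algebra over $\Ab$ ramified at the real places and at $v_0$. It is \emph{incoherent}: it does not come from an algebra over $F$. Put $\Gb=\Bb_f^\times/\Ab_f^\times$.

There is a tower $X=\varprojlim X_{U'}$ of smooth projective curves over $F$ with a right action of $\Gb$, such that for every $j$
$$
X(\Cb,\sigma_j)=B_j^\times\backslash\Hb^\pm\times\Gb ,
$$
where $B_j/F$ differs from $\Bb$ only at $\sigma_j$. The $\pi$-part of the Jacobian of $X_{U'}$ is isogenous to a power of a fixed abelian variety $A/F$ with $\mathrm{End}(A)_\Qb=k$. See \cite[Chapter 3]{YZZ13}.

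Let $x\in\Bb_f$ have trace zero and totally negative square in $F$. Let $Z_x$ be the torus $F[x]^\times/F^\times$, and let $X^x\subset X$ be the fixed locus of $Z_x(F)$. It is Galois stable. A point $[z,g]$ lies in $X^x$ exactly when $gxg^{-1}$ lies in $B_j$ and fixes $z$. So $X^x$ consists of two $Z_x(\Ab_f)$-orbits, each isomorphic to $Z_x(F)\backslash Z_x(\Ab_f)$. By Shimura reciprocity, the Galois group of $F[x]$ acts on each orbit through the Artin map or its inverse.

At $v=v_0$ we use the \v Cerednik--Drinfeld uniformization, see \cite{Va98} and \cite[Chapter 8]{YZZ13}. Let $B'/F$ differ from $\Bb$ only at $v$, and put $G'=B'^\times/F^\times$. There is a pro-finite \'etale $\Gb_v$-torsor $\Mc$ over Drinfeld's half plane, with a commuting continuous lift of the action of $G'(F_v)=\mathrm{PGL}_2(F_v)$, such that
\begin{equation}\label{eq:CD}
X(\Cb_v)=G'(F)\backslash\Mc(\Cb_v)\times\Gb^v .
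\end{equation}
This identification is $\Gb$-equivariant and rigid analytic at each finite level.

\section{Logarithmic Periods}\label{sec:log}
This section does not need \eqref{eq:JL}.

\subsection{Logarithmic Periods I}
Let $U_1=\{y\in\Ab_f^\times: a(y)\in U\}$. Each component of $F^\times\backslash\Ab^\times/U_1$ has the form $\Rb^n/L$, with coordinates $u_j=\log|y_j|$ and a lattice $L\subset\Lambda$ of rank $n-1$. We orient it by $du_1\wedge\dots\wedge du_n$. Hecke's cycle $C$ is the image of this manifold under $y\mapsto[iy_\infty,a(y_f)]$, weighted by $\mathrm{vol}(U_1)$. There are constants $M>0$ and $\Omega_\tau\neq0$ such that
\begin{equation}\label{eq:Hecke}
\int_C|y|^s\,c\,\omega_\pi=M^s\,\Gamma(1+s)^n\sum_\tau\tau(c)\frac{L(\pi^\tau,\frac12+s)}{\Omega_\tau}\qquad(c\in k).
\end{equation}
In particular, $\int_C\omega=0$ for all $\omega\in\Hc_\pi$.

On each component, choose a fundamental domain that is the sum of a parallelotope and the line $\Rb(1,\dots,1)$. Lift $\ell$ on it to a function $\tilde\ell=u+\mathrm{const}$ with values in $\Rb^n$. The jumps of $\tilde\ell$ across the walls lie in $\Lambda$. By Stokes' theorem, they define an $(n-1)$-cycle $W$ with coefficients in $\Lambda$ such that
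\begin{equation}\label{eq:Stokes}
\int_C\tilde\ell\,d\beta=\int_W\beta-\big(\Phi_j(\beta)\big)_j,\qquad\Phi_j(\beta):=\int_Cdu_j\wedge\beta ,
\end{equation}
for every rapidly decreasing $(n-1)$-form $\beta$. A projector $e$ kills homology in degree $n-1$, so $eW=\partial\Sigma$ for a chain $\Sigma$ with coefficients in $\Lambda$. For $\omega\in\Hc_\pi$ of level $U$, we define
\begin{equation}\label{eq:L}
\Lc(\omega):=\int_C\tilde\ell\,\omega-\int_\Sigma\omega\ \in\Cl .
\end{equation}

\begin{lemma}\label{lem:L}
The $\Qb$-linear map $\Lc$ is independent of all choices. It satisfies $\Lc(\omega)=\Lc(\mu(\omega)\omega_\pi)$ and $\deg\Lc(\omega)=\int_C\log|y|\,\omega$.
\end{lemma}
\begin{proof}
Two choices of $\Sigma$ differ by a cycle with coefficients in $\Lambda$, and $\omega$ has rational periods. If $e'W=\partial\Sigma'$ for another projector, then $e'\Sigma-e\Sigma'$ is such a cycle, and $e\omega=e'\omega=\omega$. Two lifts of $\ell$ differ by a $\Lambda$-valued step function, that is, by an $n$-chain $R$. Then $W$ changes by $\partial R$, and we may change $\Sigma$ by $eR$. This leaves \eqref{eq:L} unchanged. To compare two levels, pull back $\tilde\ell$ and push forward $\Sigma$.

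Translation by $a(\Ab_f^\times)$ preserves $C$ and adds a constant to $\ell$. As $\int_C\omega=0$, it preserves $\Lc$, so $\Lc$ factors through $\mu$. The last claim holds because $\deg\Lambda=0$.
\end{proof}

We will compute $\Phi_j$ with a resolvent in the variable $z_j$ alone. Let $d_j$ be the exterior derivative in $z_j$, let $d_j^*$ be its adjoint, and let $\Delta_j=dd_j^*+d_j^*d$ be the Laplacian in $z_j$. Write $\alpha^{(j)}$ for the part of a form $\alpha$ of degree zero in $z_j$, so that $\Phi_j(\alpha)=\Phi_j(\alpha^{(j)})$.

For $s>1$, let $R_s=(\Delta_j+s(s-1))^{-1}$ act on such parts. It is convolution in $z_j$ with $\frac1{2\pi}Q_{s-1}(\cosh\mathrm{dist})$. This kernel is positive, has mass $1/s(s-1)$, and has exponential moments of every order $\kappa<s-1$. Moving a distance $\rho$ changes the height in the cusps by a factor of at most $e^\rho$. So if $\alpha$ decreases rapidly, then $R_s\alpha^{(j)}$ is $O(\min(|y|,|y|^{-1})^{\kappa})$ on $C$.

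\begin{lemma}\label{lem:res}
Let $\beta=(T_\pf-\Nm\pf-1)\beta_0$, where $\beta_0$ is a rapidly decreasing $(n-1)$-form. Then
$\Phi_j(\beta)=\lim_{s\to1^+}\Phi_j\big(R_s(d_j^*d\beta)^{(j)}\big)$.
\end{lemma}
\begin{proof}
We have $d_j^*d\beta=\Delta_j\beta-dd_j^*\beta$. The operator $R_s$ commutes with $d_i$ for $i\ne j$, so the second term contributes $\Phi_j(dR_s(d_j^*\beta)^{(j)})$. This vanishes by Stokes' theorem. As $R_s\Delta_j=1-s(s-1)R_s$, it remains to show that $\Phi_j(s(s-1)R_s\beta^{(j)})\to0$.

Let $f(g)$ be the value of $\beta_0$ at $[g_\infty i,g_f]$ on the translates by $g_\infty$ of the unit vertical vectors at the places other than $\sigma_j$. This is a function on $G(F)\backslash G(\Ab)$, invariant under $\mathrm{SO}(2)$ at $\sigma_j$. With $f_s=s(s-1)R_sf$, we must prove that
\begin{equation}\label{eq:tozero}
\int_{F^\times\backslash\Ab^\times}\big((T_\pf-\Nm\pf-1)f_s\big)(a(y))\,d^\times y\to0 .
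\end{equation}

The functions $f_s$ and $\Delta_jf_s$, and the derivatives of $f_s$ at the other real places, are bounded uniformly in $s$. By the interior gradient estimate, the $f_s$ are uniformly Lipschitz. By the spectral theorem, they converge in $L^2$ to a function fixed by $\mathrm{SL}_2(\Rb)$ at $\sigma_j$, hence by $\mathrm{SL}_2(\Ab)$ by strong approximation. But $f_s$ changes sign under right translation by $w$ at any other real place, and $n\ge2$. So the limit is zero, and $f_s\to0$ locally uniformly.

Every $x\in\Ab$ can be written as $\alpha+yx'$ with $\alpha\in F$, $\mathbf n(x'_f)\in U$ and $x'_\infty=O(|y|^{-1/n})$, because the norm one idele class group is compact. Hence
$$
f_s(\mathbf n(x)a(y))-f_s(a(y))=O(|y|^{-1/n})
$$
uniformly in $x$ and $s$. Let $\varpi$ be a uniformizer at $\pf$. The integrand in \eqref{eq:tozero} is then
$$
f_s(a(y/\varpi))+\Nm\pf\, f_s(a(y\varpi))-(\Nm\pf+1)f_s(a(y))+O(|y|^{-1/n}).
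$$
Over $|y|\ge1$, the integral of the first three terms telescopes to integrals over fixed compact sets, so it tends to zero. The error term tends to zero pointwise, so its integral does by dominated convergence. The range $|y|\le1$ is treated in the same way, using $f_s(a(y))=f_s(a(y^{-1})w)$.
\end{proof}

\subsection{Logarithmic Periods II}
Let $K_1=F(\sqrt{\delta_1})$ and $K_2=F(\sqrt{\delta_2})$ be distinct CM extensions, with characters $\eta=\eta_1$ and $\eta_2$. Then $\delta=\delta_1\delta_2$ is totally positive and not a square. Let $\Xc$ be the variety of matrices $x=\mat b{b'}{b''}{-b}$ with $x^2=\delta$. The group $G(\Ab_f)$ acts on $\Sc=C_c^\infty(\Xc(\Ab_f),\Qb)$ by
$$
(g\varphi)(x)=\eta(\det g)\,\varphi(g^{-1}xg).
$$
At the place $\sigma_j$, put
$$
r_j(x,z)=\frac{b''|z_j|^2-2b\operatorname{Re}z_j-b'}{2\sqrt\delta\,|\operatorname{Im}z_j|}.
$$
This is the hyperbolic sine of the signed distance from $z_j$ to the axis of $x$. It satisfies $r_j(\gamma x\gamma^{-1},\gamma z)=\sgn(\det\sigma_j\gamma)\,r_j(x,z)$.

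Let $\psi$ be a smooth odd function with $\psi(r)=\frac12$ for $r\ge\epsilon$. Since $\eta$ is totally odd, each $\varphi\in\Sc^U$ defines a closed form
$$
\Theta_\varphi(z,g)=\sum_{x\in\Xc(F)}(g\varphi)(x)\;d\psi(r_1(x,z))\wedge\dots\wedge d\psi(r_n(x,z))
$$
on $Y_U$, invariant under each $z_j\mapsto\bar z_j$. By Dirichlet's unit theorem, the product of the axes of $x$ covers a compact immersed torus. So $\Theta_\varphi$ is a finite rational combination of Thom forms, supported in tubes around such tori. Its class lies in $H^n_c(Y_U,\Qb)$ and is independent of $\psi$. Let $\omega_\varphi\in\Hc_\pi$ be its $\pi$-part. The map $\varphi\mapsto\omega_\varphi$ is $G(\Ab_f)$-equivariant.

Let $\Bc_0$ be the set of $b\in F$ for which $\delta-b^2$ is totally positive, and $\Bc_j$ the set for which it is negative exactly at $\sigma_j$. With $x_b=\mat b{\delta-b^2}1{-b}$, define
\begin{align*}
O(b,\varphi)&=\int_{\Ab_f^\times}(a(y)\varphi)(x_b)\,d^\times y,\\
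\Gc_j(s,\varphi)&=\sum_{b\in\Bc_j}O(b,\varphi)\,Q_{s-1}\big(|\sigma_jb|/\sqrt{\sigma_j\delta}\big),\\
\rho(\varphi)&=\sum_{b\in\Bc_0}\int_{\Ab_f^\times}(a(y)\varphi)(x_b)\big(\tfrac12\Log(\delta-b^2)+\ell(y)\big)\,d^\times y .
\end{align*}
The integrands have compact support, and they vanish unless $b$ lies in a fixed fractional ideal. So $\rho(\varphi)$ is a finite sum, and it lies in $\Fc$.

\begin{prop}\label{prop:an}
For $\varphi\in\Sc^U$ and any projector $e$, we have
$$
2^{-n}\Lc(\omega_\varphi)=\Big(\lim_{s\to1^+}\Gc_j(s,e^2\varphi)\Big)_j+\rho(e^2\varphi).
$$
\end{prop}
\begin{proof}
Put $\phi=e^2\varphi$, and write $e\Theta_\varphi=\omega_\varphi+d\beta$ with $\beta$ rapidly decreasing. Then also $\Theta_\phi=\omega_\varphi+d(e\beta)$. Since $\int_\Sigma d\beta=\int_We\beta$, equation \eqref{eq:Stokes} gives
\begin{equation}\label{eq:three}
\Lc(\omega_\varphi)=\int_C\tilde\ell\,\Theta_\phi-\int_\Sigma e\Theta_\varphi+\big(\Phi_j(e\beta)\big)_j .
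\end{equation}

Each $x\in\Xc(F)$ equals $a(\alpha)^{-1}x_ba(\alpha)$ for unique $b\in F$ and $\alpha\in F^\times$. Hence integrals over $C$ unfold to sums over $b$ of integrals over $\Ab^\times$. Put $t_j=|\sigma_jb|/\sqrt{\sigma_j\delta}$ and $u'_j=u_j-\frac12\log|\sigma_j(\delta-b^2)|$. On each of the $2^n$ components of $(\Rb^\times)^n$, we have
\begin{equation}\label{eq:r}
r_j(x_b,iy)=\begin{cases}(1-t_j^2)^{1/2}\sinh u'_j&\text{if }t_j<1,\\ (t_j^2-1)^{1/2}\cosh u'_j&\text{if }t_j>1.\end{cases}
\end{equation}

Consider all the tubes that occur in $e(e\Theta_\varphi)$, before any cancellation. The corresponding $b$ lie in a fractional ideal. By \eqref{eq:r}, for small $\epsilon$ these tubes meet $C$ only near the finitely many points with $b\in\Bc_0$ and $u'=0$. Choose the walls to avoid these points, and then take $\epsilon$ small. Now $\partial\Sigma=eW$ misses the tubes of $e\Theta_\varphi$. So the middle term of \eqref{eq:three} is an intersection number with coefficients in $\Lambda$, and it vanishes in $\Cl$.

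The form $d\psi(r_j)$ has integral $1$ and an even density in $u'_j$ if $t_j<1$. It has integral $0$ if $t_j>1$. So the first term of \eqref{eq:three} evaluates $\tilde\ell$ at the points $u'=0$, and it equals $2^n\rho(\phi)$.

For the last term, we apply Lemma \ref{lem:res} with $d_j^*d(e\beta)=d_j^*\Theta_\phi$. On functions of $r=r_j$, the Laplacian is $\Delta=-\partial_r(1+r^2)\partial_r$. Let $g_s=R_s\Delta\psi$, which is an odd function of $r$. The unfolding converges absolutely, since the kernel of $R_s$ is positive and the tubes have compact image. The sign $(-1)^{j-1}$ from $d_j^*$ cancels the one from reordering $du_j$. Hence
$$
\Phi_j(R_sd_j^*\Theta_\phi)=2^n\sum_{b\in\Bc_0\cup\Bc_j}O(b,\phi)\int_\Rb g_s(r_j(x_b,iy))\,du_j .
$$
The terms with $b\in\Bc_0$ vanish because $g_s$ is odd. In the remaining terms, $r_j>\epsilon$ by our choice of $\epsilon$.

Let $o_s$ and $q_s$ be the solutions of $(\Delta+s(s-1))f=0$ with $o_s(0)=0$, $o_s'(0)=1$ and $q_s(r)\sim r^{-s}$ as $r\to\infty$. For $r\ge\epsilon$, variation of constants gives
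$$
g_s=\kappa(s)q_s,\qquad\kappa(s)=q_s(0)^{-1}\int_0^\infty o_s\,\Delta\psi\,dr .
$$
Since $o_1=\arctan$ and $q_1=\operatorname{arccot}$, integration by parts gives $\kappa(1)=1/\pi$. For $h(t,u)=q_s(\sqrt{t^2-1}\cosh u)$, direct differentiation shows that
$$
\partial_t(t^2-1)\partial_th-s(s-1)h=(t^2-1)^{-1}\partial_u^2h .
$$
So $\int_\Rb h\,du$ solves Legendre's equation, and it is asymptotic to $t^{-s}\int_\Rb\cosh^{-s}u\,du$. It therefore equals $\kappa_1(s)Q_{s-1}(t)$, with $\kappa_1$ continuous and $\kappa_1(1)=\pi$. Thus
$$
\Phi_j(R_sd_j^*\Theta_\phi)=2^n\kappa(s)\kappa_1(s)\,\Gc_j(s,\phi),
$$
and we let $s\to1$.
\end{proof}

\section{Orbital Integrals}\label{sec:orb}
From now on we assume \eqref{eq:JL}. Let $S$ be a finite set of finite places. We require it to contain the places above $2$, the ramified places of $\pi$, and at least one place other than $v_0$. By (P1), there is a quadratic field $K_0/F_{v_0}$ with $\epsilon(\pi_{v_0},\eta_{K_0})=-1$.

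Suppose that a CM extension equals $K_0$ at $v_0$ and splits at the other places of $S$. Then an odd number of its signs $\epsilon(\pi_v,\eta_v)$ equal $-1$, so the corresponding twist of $\pi$ has root number $1$. By (P4), we can choose such a field $K_2$ with $L(\pi\otimes\eta_2,\frac12)\ne0$. Let $S'$ be the union of $S$ and the finite places ramified in $K_2$. By (P4) again, choose a second such field $K_1$ with $L(\pi\otimes\eta_1,\frac12)\ne0$, which splits at $S'\smallsetminus S$ and ramifies at some finite place $v_1\notin S'$.

Let $\Xc'$ be the set of $x\in\Bb_f$ with trace zero and $x^2=\delta_2$. Let $\xi\in\Bb_f$ have trace zero and $\xi^2=\delta_1$. We specify $\xi$ below. Give the image of $\Oc_{K_1,v}^\times$ in $Z_\xi(F_v)$ volume one.

Let $b\in F_v$ with $b^2\ne\delta$. If $x\in\Xc'_v$ has $\tr(\xi x)=2b$, then $x-b\xi/\delta_1$ anticommutes with $\xi$ and has square $(\delta-b^2)/\delta_1$. So such an $x$ exists exactly when $\Bb_v$ is the quaternion algebra
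$$
B(b):=(\delta_1,\,b^2-\delta).
$$
By Hilbert's Theorem 90, these $x$ then form one free orbit of $Z_\xi(F_v)$. The same holds over $F$. For $\varphi'_v\in C_c^\infty(\Xc'_v,\Qb)$, put
$$
O'(b,\varphi_v')=\int_{Z_\xi(F_v)}\varphi_v'(t^{-1}xt)\,dt,
$$
or zero if there is no such $x$. We say that $\varphi_v$ \emph{matches} $\varphi'_v$ if the local integrals satisfy $O(b,\varphi_v)=O'(b,\varphi'_v)$ for all these $b$.

Multiplying $\delta_1$ and $\delta_2$ by squares only rescales $\xi$, $x$ and $b$. For $v\notin S'$, we may therefore assume locally that $\delta_2$ is a unit and $\ord_v\delta_1\in\{0,1\}$. For integral $x\in\Xc(F_v)$, the binary form $u\mapsto\det(u,xu)$ has discriminant $4\delta$. It is non-zero modulo $v$, and has rank one modulo $v$ if $\eta_v$ is ramified. Let $\varphi_v^\circ(x)$ be the common value of $\eta_v$ on the units that this form represents on $\Oc_v^2$, and put $\varphi_v^\circ(x)=0$ for non-integral $x$. Then $\varphi_v^\circ$ is fixed by $G(\Oc_v)$ under the twisted action, and it is supported on a single $G(\Oc_v)$-orbit.

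\begin{lemma}\label{lem:match}
\begin{enumerate}[(a)]
\item If $v$ splits in $K_1$, take $\xi_v=\sqrt{\delta_1}\mat100{-1}$. Then every $\varphi_v$ matches $\varphi'_v(x)=\varphi_v(\sqrt{\delta_1}\,x)$, and this assignment commutes with $G(F_v)$.
\item If $v\notin S'$ does not split in $K_1$, take $\xi_v=\mat0{\delta_1}10$. Then $\varphi_v^\circ$ matches the characteristic function of the integral matrices.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a) the two integrals are the same. In (b), both vanish unless $b\in\Oc_v$. Since $a(y)^{-1}x_ba(y)=\mat b{(\delta-b^2)/y}y{-b}$, for $b\in\Oc_v$ we find
$$
O(b,\varphi_v^\circ)=\begin{cases}\frac12(1+\eta_v(b^2-\delta))&\text{if $v$ is inert},\\ 1&\text{if $v$ is ramified and }b\in\Oc_v^\times,\\ 1+\eta_v(b^2-\delta)&\text{if $v$ is ramified and }b\notin\Oc_v^\times.\end{cases}
$$
The $x\in\Xc_v'$ with $\tr(\xi x)=2b$ are the matrices $\mat{\zeta_1}{b+\zeta_0}{(b-\zeta_0)/\delta_1}{-\zeta_1}$ for which $\zeta=\zeta_0+\zeta_1\sqrt{\delta_1}$ has norm $b^2-\delta$. Such a $\zeta$ is integral, so $x$ is integral exactly when $\zeta_0\equiv b\bmod\delta_1$. This is automatic in the first and third cases. In the second case $b^2-\delta$ is a square, and the congruence holds for half of the $\zeta$. The volume of $Z_\xi(F_v)$ is $1$ if $v$ is inert and $2$ if $v$ is ramified, so $O'=O$.
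\end{proof}

The local factor $\Sc_v\otimes\Cb$ is compactly induced from the character $\eta\circ\det$ of the torus attached to $K_3=F(\sqrt\delta)$. The field $K_3$ splits at all places of $S$. By (P1), there is a unique non-zero equivariant map $p_v:\Sc_v\otimes\Cb\to\pi_v$ up to scalars. Let $J_v$ be its composite with the $a(F_v^\times)$-invariant functional.

\begin{lemma}\label{lem:reg}
For $v=v_0$, there is a $\varphi_v\in\Sc_v$ with $J_v(\varphi_v)\ne0$ that is supported where $b^2\ne\delta$ and $B(b)\cong\Bb_v$. For any $\xi_v$, it matches a function $\varphi'_v$ supported where $\tr(\xi_v x)^2\ne4\delta$.
\end{lemma}
\begin{proof}
We rescale so that $\delta=1$ and drop the index $v$. We use the Kirillov model for an additive character $\psi_0$ of conductor $\Oc$, with inner product $\int f\bar f'd^\times y$. Pull back $J$ along $g\mapsto g\mat100{-1}g^{-1}$ and twist by $\eta(\det g)$. This gives the distribution $J(g)=(\pi(g)\eta,1)$ on $G$, where the functions $\eta$ and $1$ are regarded as generalized vectors. By the local functional equation \cite[Theorem 2.18]{JL70},
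$$
J(a(y)g\,a(y'))=\eta(y')J(g),\qquad J(wgw^{-1})=\epsilon(\pi,\tfrac12)\epsilon(\pi\otimes\eta,\tfrac12)J(g).
$$

We have $b^2-1=4g_{11}g_{12}g_{21}g_{22}/\det(g)^2$. On the regular set $b^2\ne1$, the first relation says that $J$ is $\eta(g_{21}/g_{22})$ times a distribution in $b$. Conjugation by $w$ preserves $b$ and multiplies this factor by $\eta(1-b^2)$. So on the regular set, $J$ is supported where $\eta(b^2-1)=\epsilon(\pi,\eta)=-1$. These are the $b$ for which $B(b)$ is a division algebra.

Suppose that $J$ vanishes on the regular set. The matrix $g=w\mathbf n(x)w^{-1}\mathbf n(u)$ is regular when $xu\ne0,1$. So on $xu\ne0$, the distribution $J(g)$ is supported on the curve $xu=1$, which is a single orbit under conjugation by $a(F^\times)$. Hence there is a constant $c$ with
$$
\int J(g)f(u)\,du=c\,\eta(x)f(1/x)\qquad(x\in\Oc^\times,\ f\in C^\infty(\Oc^\times)).
$$
Take for $f$ a character of $\Oc^\times$ of large conductor $m$, extended by zero. The left hand side is then
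$$
\pm\int\psi_0(xy)\,\big(\pi(w)(\eta\hat f)\big)(y)\,d^\times y .
$$
The function $\eta\hat f$ is supported on $\ord y=-m$. There it has absolute value $\Nm v^{-m/2}$ and transforms under $\Oc^\times$ by a character of conductor $m$. The twist of $\pi$ by such a character has conductor $2m$ and trivial $L$-factor. By the functional equation, $\pi(w)(\eta\hat f)$ has the same three properties. The integral is thus a Gauss sum, and $|c|$ is a fixed non-zero multiple of $\Nm v^{-m}$ for all large $m$. This is impossible.

Rational-valued functions span all test functions, so $\varphi$ exists. Since $Z_\xi(F)$ and $\Xc'$ are compact, it matches $\varphi'(x)=O(\frac12\tr(\xi x),\varphi)/\mathrm{vol}\,Z_\xi(F)$, extended by zero.
\end{proof}

\begin{prop}\label{prop:test}
There are $\varphi=\otimes\varphi_v$ and $\varphi'=\otimes\varphi'_v$, matching at every finite place, with $\mu(\omega_\varphi)\ne0$. We can take $\varphi_v=\varphi_v^\circ$ for $v\notin S'$, and the components at $v_0$ as in Lemma \ref{lem:reg}.
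\end{prop}
\begin{proof}
Pairing $\Theta_\varphi$ with a holomorphic $n$-form belonging to $\pi$ integrates that form over the tori. As $\varphi$ and the form vary, we obtain the $(K_3^\times/F^\times,\eta\circ\det)$-periods of all vectors of lowest weight at infinity, the weight being taken at a point on the axes. The relevant $L$-value is $L(\pi\otimes\eta_1,\frac12)L(\pi\otimes\eta_2,\frac12)\ne0$. The archimedean functional takes the value $\int_0^\infty e^{-2\pi y}dy\ne0$ on the lowest weight vector. By (P3), the map $\Sc\otimes\Cb\to\pi_f$ induced by $\varphi\mapsto\omega_\varphi$ is non-zero.

By multiplicity one, this map is the tensor product of the $p_v$. So it suffices to have $J_v(\varphi_v)\ne0$ for all $v$. For $v\notin S'$, this follows from (P2). At $v_0$, it is Lemma \ref{lem:reg}. At the other places of $S'$, the map $p_v$ is onto and Lemma \ref{lem:match}(a) allows any $\varphi_v$.
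\end{proof}

\section{Heights of CM Divisors}
We keep the data of Proposition \ref{prop:test}. Fix neat factorizable levels $U$ and $U'$ that fix $\varphi$ and $\varphi'$ and are maximal outside $S'$. Let $\Tb$ be the polynomial ring over $\Qb$ in the $T_v$ with $v\notin S'$ split in $K_1$, and let $\theta:\Tb\to k$ give the eigenvalues of $\pi$. By Lemma \ref{lem:match}(a), $T\varphi$ and $T\varphi'$ are sums of matching pure tensors for every $T\in\Tb$.

\begin{lemma}\label{lem:Hecke}
The map $\theta$ is onto. There is a projector $e\in\Tb$ that also projects $H^*(X_{U'})$ onto its $\pi$-part. We may require the same for the functions on $G'(F)\backslash G'(\Ab_f)$ of any given level that is maximal outside $S'$.
\end{lemma}
\begin{proof}
The modules are finite dimensional. So it suffices to show that $\Tb$ separates each $\pi^\tau$ from every other eigensystem in them, including the other conjugates of $\pi$. The non-cuspidal systems violate the bound $|\tau\theta(T_v)|\le2\sqrt{\Nm v}$. If a cuspidal $\pi'$ agrees with $\pi^\tau$ on $\Tb$, then their Galois representations agree over $K_1$ by Chebotarev's theorem. So $\pi'$ is $\pi^\tau$ or $\pi^\tau\otimes\eta_1$. The latter is ramified at $v_1$ and does not occur.
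\end{proof}

Give both orbits in $X^\xi$ the Haar measure of Section \ref{sec:orb}. The push-forward of this measure to $X_{U'}$ is a $\Qb$-divisor $D_1$. For a $U'$-invariant $\phi'\in C_c^\infty(\Xc',\Qb)$, let $D(\phi')$ be the divisor on $X_{U'}$ whose multiplicity at the image of $P\in X$ is
$$
\sum_{x\in\Xc',\ P\in X^x}\phi'(x).
$$
Both divisors are defined over $F$, since the Galois action commutes with $\Gb$. They are disjoint because $K_1\ne K_2$, and $D(T\phi')=TD(\phi')$. After applying $e$, they have degree zero on each component. For $T\in\Tb$ and a real or finite place, put
$$
i_j(T)=(eD_1,eD(T\varphi'))_j,\qquad i_v(T)=(eD_1,eD(T\varphi'))_v .
$$

\begin{lemma}\label{lem:arch}
We have $i_j(T)=-2\lim_{s\to1^+}\Gc_j(s,e^2T\varphi)$.
\end{lemma}
\begin{proof}
The operator $e$ is symmetric and commutes with the resolvent kernel. So we may evaluate the kernel on $D_1\times D(\phi')$, where $\phi'=e^2T\varphi'$. Choose $g_0$ with $\xi_0=g_0\xi g_0^{-1}\in B_j$. Then $X^\xi$ consists of the points $[z,g_0t]$, where $z$ is one of the two fixed points of $\xi_0$.

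Let $x\in B_j$ have $x^2=\delta_2$ and $\tr(\xi_0x)=2b$. The hyperbolic cosine of the distance from $z$ to the fixed point of $x$ in the same half plane is $|\sigma_jb|/\sqrt{\sigma_j\delta}$. The value of the kernel is therefore
$$
-2\int_{Z_\xi(F)\backslash Z_\xi(\Ab_f)}\sum_x\phi'(t^{-1}g_0^{-1}xg_0t)\,Q_{s-1}\big(|\sigma_jb|/\sqrt{\sigma_j\delta}\big)\,dt .
$$
This unfolds to $-2\sum O'(b,\phi')Q_{s-1}(|\sigma_jb|/\sqrt{\sigma_j\delta})$, summed over the $b$ with $B(b)\cong B_j$. If $O'(b,\phi')\ne0$, then $B(b)$ agrees with $\Bb$ at all finite places, and the condition $B(b)\cong B_j$ is equivalent to $b\in\Bc_j$. Matching finishes the proof.
\end{proof}

\begin{lemma}\label{lem:v0}
We can choose $e$ such that $i_{v_0}(T)=0$ for all $T\in\Tb$.
\end{lemma}
\begin{proof}
Let $v=v_0$. We treat the two orbits in $X^\xi$ separately. Take a point $[z_1,g_1]$ of one of them in \eqref{eq:CD}. As it is fixed by $Z_\xi(F)$, the element $g_1\xi^vg_1^{-1}$ lies in $B'$. This defines an embedding $\iota:Z_\xi\to G'$ with $\iota(t)z_1=z_1t_v$ for $t\in Z_\xi(F)$. By continuity,
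\begin{equation}\label{eq:orbit}
[z_1,g_1]\,t=[\iota(t)_vz_1,\ \iota(t)^vg_1]\qquad(t\in Z_\xi(\Ab_f)).
\end{equation}

The operators in $\Tb$ do not change the coordinate in $\Mc$. So the points of all the $D(T\varphi')$ come from finitely many $G'(F_v)$-orbits in $\Mc/U'_v$. These orbits are closed, since $G'(F_v)$ acts properly on Drinfeld's half plane.

We claim that none of them contains the image of $z_1$. Otherwise, by the $U'_v$-invariance of $\varphi'$, there would be a point $[hz_1,g_2]\in X^x$ with $h\in G'(F_v)$ and $\varphi'_v(x_v)\ne0$. The group $\{t\in\Gb_v:z_1t\in G'(F_v)z_1\}$ would then contain $1+\xi_v$ and $1+x_v$. This group is isomorphic to the stabilizer of a point of Drinfeld's half plane, so it is abelian. Elements of non-zero trace that commute up to a scalar commute. Hence $x_v\in F_v\xi_v$ and $\tr(\xi_vx_v)^2=4\delta$, contrary to Lemma \ref{lem:reg}.

Choose a disc $\mathcal D\subset\Mc/U'_v$ around $z_1$ that avoids these orbits, and a compact open subgroup $U_0\subset G'(F_v)$ with $U_0z_1\subset\mathcal D$. Take $e$ as in Lemma \ref{lem:Hecke} for the level $U_0U'^v$, with $U_0$ small enough for both orbits.

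Let $D=eD(T\varphi')$. The symbol $(\,\cdot\,,D)_v$ is given by evaluating a N\'eron function $g_D$, which is harmonic on the analytic curve away from $D$ \cite{Th05}. Its pull-back to any disc avoiding $D$ is therefore constant. Applying this to the translates of $\mathcal D$, we see that
$$
f(h)=g_D([h_vz_1,h^v])
$$
is a function on $G'(F)\backslash G'(\Ab_f)/U_0U'^v$. By \eqref{eq:orbit}, our orbit contributes $\int(ef)(\iota(t)g_1)\,dt$ to $i_v(T)$. Now $ef$ lies in the $\pi$-part. By (P1) and the choice of $K_0$, neither $\pi_v$ nor its conjugates have a non-zero $K_0^\times$-invariant functional. So the integral vanishes.
\end{proof}

We fix such an $e$.

\begin{lemma}\label{lem:split}
Let $v\in S$ with $v\ne v_0$. If $i_v(T)$ depends only on $\theta(T)$, then $i_v=0$.
\end{lemma}
\begin{proof}
Choose $\qf\notin S'$, split in $K_1$ and inert in $K_2$, with $F_\qf=\Qb_q$. Let $T_{(m)}\in\Tb$ be the sum over the vertices at distance $m$ in the tree at $\qf$. Fix $T\in\Tb$. The functions $eTT_{(m)}\varphi'$ have bounded denominators. They are supported on those $x$ for which the order $F_\qf[x]\cap M_2(\Oc_\qf)$ has conductor divisible by $\qf^{m-O(1)}$.

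Let $P\in X^x$ for such an $x$, and let $f$ be the residue degree over $F_v$ of its image in $X_{U'}$. The place $v$ splits in $K_2$ as $v'v''$. By Shimura reciprocity, some element of valuation $\pm f$ at $v'$ lies in $Z_x(F)(Z_x(\Ab_f)\cap U')$. Applying $t\mapsto t/\bar t$, we obtain a $u\in K_2$ of relative norm one, with divisor $f(v'-v'')$ and $u\equiv1\bmod\qf^{m-O(1)}$.

The elements of relative norm one with divisor in $\Zb(v'-v'')$ form the product of a finite group and an infinite cyclic group $u_0^\Zb$. So $u$ is $u_0^r$ times a root of unity, with $r\mid f$. The $\qf$-adic logarithm of $u_0$ is non-zero, so $\ord_qf\ge\ord_qr\ge m-O(1)$.

On a regular model, the intersection number of a divisor with the closure of a closed point is divisible by the residue degree of that point. The extension of $eD_1$ to the model does not depend on $m$. So there is an integer $N\geq 1$ with $i_v(TT_{(m)})\in N^{-1}q^m\Zb$ for all $m$.

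On the other hand, all conjugates of $\theta(T_{(m)})$ are $O(mq^{m/2})$. By hypothesis, $i_v$ is a $\Qb$-linear form on $k$, so $i_v(TT_{(m)})=O(mq^{m/2})$. It must vanish for large $m$. By the three-term Hecke recursion, $\theta(T_{(m)})\ne0$ for infinitely many $m$. Letting $\theta(T)$ run through a basis of $k$, we get $i_v=0$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2(\Ab)$ of parallel weight two and root number $-1$ that satisfies \eqref{eq:JL}.
\begin{enumerate}[(i)]
\item If $L'(\pi,\frac12)\ne0$, then $A(F)_\Qb$ and $A^\vee(F)_\Qb$ are $k$-lines, and they have generators $P$ and $Q$ such that
$$
\Lc(c\,\omega_\pi)=\langle cP,Q\rangle\qquad\text{for all }c\in k .
$$
\item If $L'(\pi,\frac12)=0$, then $\Lc$ vanishes on $\Hc_\pi$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $V\subset\Cl$ be the $\Qb$-span of $\Lc(\Hc_\pi)$ and $\langle A(F),A^\vee(F)\rangle$. It is finite dimensional, by Lemma \ref{lem:L} and the Mordell--Weil theorem, and it depends only on $\pi$. We may therefore start Section \ref{sec:orb} with a set $S$ so large that
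\begin{equation}\label{eq:S}
V\cap\Fc\subset\bigoplus_{v\in S}\Qb[v].
\end{equation}

Let $P_1$ and $P_2$ be the classes of $eD_1$ and $eD(\varphi')$. They lie in the $\pi$-part of the Jacobian, which is isogenous to a power of $A$. Hence for $T\in\Tb$, the element
$$
\mathcal E(T):=\Lc(\theta(T)\omega_\varphi)+2^{n-1}\langle P_1,\theta(T)P_2\rangle
$$
lies in $V$ and depends only on $\theta(T)$. We expand it by Proposition \ref{prop:an}, applied to $T\varphi$, and by \eqref{eq:MT}. The archimedean terms cancel by Lemma \ref{lem:arch}, which leaves
$$
\mathcal E(T)=2^n\rho(e^2T\varphi)+2^{n-1}\sum_vi_v(T)[v]\ \in\Fc .
$$

Let $v\in S$. We claim that $[v]$ does not occur in $\rho(e^2T\varphi)$. Suppose that some $b\in\Bc_0$ and some pure tensor in $e^2T\varphi$ contribute to its coefficient. Then the local orbital integrals at all finite places other than $v$ are non-zero. By matching, $B(b)$ agrees with $\Bb$ at those places. It also agrees at $v$: both algebras are split if $v\ne v_0$, and at $v_0$ this is the support condition of Lemma \ref{lem:reg}. Finally, $B(b)$ is totally definite because $b\in\Bc_0$. This contradicts the incoherence of $\Bb$.

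The coefficient of $[v]$ in $\mathcal E(T)$ is thus $2^{n-1}i_v(T)$. In particular, $i_v(T)$ depends only on $\theta(T)$. By Lemmas \ref{lem:v0} and \ref{lem:split}, it vanishes for all $v\in S$. Now \eqref{eq:S} forces $\mathcal E(T)=0$. Since $\theta$ is onto, Lemma \ref{lem:L} gives
\begin{equation}\label{eq:final}
\Lc(c\,\omega_\pi)=-2^{n-1}\big\langle P_1,\ c\,\mu(\omega_\varphi)^{-1}P_2\big\rangle\qquad(c\in k).
\end{equation}

The point $P_1$ is a sum of two Heegner points for $K_1$ and the trivial character. By \cite[Theorem 1.2]{YZZ13}, such points are torsion when $L'(\pi,\frac12)L(\pi\otimes\eta_1,\frac12)=0$. This proves (ii).

In case (i), $\deg\Lc\ne0$ by \eqref{eq:Hecke} and Lemma \ref{lem:L}, so $P_1\ne0$. The variety $A$ does not acquire complex multiplication over $K_1$, since $\pi\not\cong\pi\otimes\eta_1$. In this situation, a non-torsion Heegner point implies $\dim_kA(K_1)_\Qb=1$ \cite[Theorem 3.2]{Ne07}. So $A(F)_\Qb$ and $A^\vee(F)_\Qb$ are $k$-lines, and \eqref{eq:final} takes the stated form.
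\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro}]
Here $k=\Qb$, and $A$ is isogenous to $E$ by Faltings' theorem. Theorem \ref{thm:main} gives (ii). In case (i), it gives $\Lc(\omega_E)=\gamma\,\mathbf h(P)$ for some $\gamma\in\Qb^\times$, and taking degrees determines $\gamma$.
\end{proof}

\begin{exmp}
Let $F$ be real quadratic of narrow class number one, with discriminant $d_F$ and different $\mathfrak d$. Let $\varepsilon>1$ generate the totally positive units, and let $E$ and $P$ be as in Theorem \ref{thm:intro}(i). Then $C=\Rb_+^2/\varepsilon^\Zb$, and $\omega_E$ restricts to $\frac{\pi^2}{d_F\Omega_E}f(y_1,y_2)\,dy_1dy_2$, where
$$
f(y_1,y_2)=\sum_{0\ne\nu\in\mathfrak d^{-1}}a_E(\nu\mathfrak d)\,e^{-2\pi(|\nu|y_1+|\nu'|y_2)} .
$$
There is one wall, the diagonal path from $0$ to $i\infty$. Let $\Sigma_0$ be a rational $2$-chain bounding its image under a projector. Choose $\alpha\in F^\times\otimes\Qb$ with $\ord_v\alpha=\lambda_v(P)$ for all $v$. The difference of the two coordinates in Theorem \ref{thm:intro} gives
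\begin{multline*}
\frac{2\pi^2}{d_F\Omega_E}\int_1^\varepsilon\left(\int_0^\infty f(rt,r/t)\,r\,dr\right)\log t\,\frac{dt}t-\log\varepsilon\int_{\Sigma_0}\omega_E\\
\equiv\frac\gamma2\left(\lambda_1(P)-\lambda_2(P)+\log\left|\frac\alpha{\alpha'}\right|\right)\pmod{\Qb\log\varepsilon}.
\end{multline*}
The outer integral has the same shape as the one that defines the mock Maass forms of \cite{LR23}. Its value now contains, next to the logarithm of an element of $F$, the logarithms of two values of Weierstrass $\sigma$-functions.
\end{exmp}

Proposition \ref{prop:an} holds without \eqref{eq:JL}, and it is natural to expect the same of Theorem \ref{thm:intro}. Our proof does not reach that case, since no Shimura curve is available. It also remains open whether higher powers of $\tilde\ell$ can be corrected so as to compute Mazur--Tate regulators in higher rank.

\end{document}
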